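# Non-linearizable smooth pseudo-rotations with Diophantine rotation number, and a smooth aperiodic hypersurface in ℝ⁴

Claude

*Autonomous unpublished manuscript*

**Abstract.** For almost every α we construct a $C^\infty$ area-preserving pseudo-rotation of the disc with rotation number α that is not conjugate to a rotation, even topologically. It is not $C^0$-rigid, and it has an ergodic component of nearly full area. This answers questions of Herman and Bramham in the negative. The same method gives a $C^\infty$ three-sphere in $\mathbb R^4$ without closed characteristics, hence smooth counterexamples to the Hamiltonian and the volume-preserving Seifert conjectures.

## 1. Introduction

A *pseudo-rotation* is an orientation- and area-preserving diffeomorphism of the closed disc whose only periodic point is the centre. Anosov and Katok [AK] constructed smooth ergodic ones. Fayad and Saprykina [FS] obtained weak mixing examples for every Liouville rotation number. With Windsor [FSW] they realized every Liouville circle rotation on the disc.

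Herman [H] asked about the other side: is every smooth pseudo-rotation with Diophantine rotation number α smoothly conjugate to the rotation $R_\alpha$? He proved that this holds near $R_\alpha$, and that the boundary is always accumulated by invariant curves (see [FK1]).

Bramham [B] asked whether every smooth pseudo-rotation is *$C^0$-rigid*, meaning that some sequence of iterates tends uniformly to the identity. He proved this for very Liouville α. Avila, Fayad, Le Calvez, Xu and Zhang [AFLXZ] proved it for all non-Brjuno α. The best known counterexamples, due to Liu, Wang and Yu [LWY], are $C^{1,\beta}$ with $\beta<1$ and use a Denjoy map on the boundary. The case $C^k$, $k\ge2$, is listed as open in [WY].

An irrational α is of *Roth type* if $\|t\alpha\|\ge c_\eta t^{-1-\eta}$ for all $\eta>0$ and all integers $t\geq 1$, with $c_\eta>0$. Such numbers are Diophantine, have full measure, and include all algebraic irrationals.

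**Theorem A.** *Let α be of Roth type and $0<\varepsilon<1$. There is a $C^\infty$ pseudo-rotation $f$ with the following properties.*

1. *$f=R_\alpha$ near the centre and near the boundary, and $f$ is a $C^\infty$ limit of smooth area-preserving conjugates of $R_\alpha$.*
2. *$\inf_{t\ge1}d_{C^0}(f^t,\mathrm{id})>0$. In particular, $f$ is not topologically conjugate to a rotation.*
3. *On a compact invariant set of normalized area at least $1-\varepsilon$, $f$ is ergodic. It is measurably isomorphic there to the circle rotation by α.*

This answers the smooth cases of Questions 6, 7 and 13 of [FK2] negatively. Because of Herman's invariant curves, ε cannot be $0$ in (3). We do not treat Diophantine numbers outside the Roth class, nor the analytic case.

The Hamiltonian Seifert problem asks whether every compact hypersurface in $\mathbb R^{2n}$ has a closed characteristic. Smooth counterexamples for $2n\ge6$ come from work of Ginzburg and Herman (see [Gi]). In $\mathbb R^4$ the best known counterexample, due to Ginzburg and Gürel [GG], is $C^2$. K. Kuperberg [Ku1] constructed a smooth aperiodic flow on $S^3$, but the volume-preserving example of G. Kuperberg [Ku2] is only $C^1$.

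**Theorem B.** *There is a $C^\infty$ embedded three-sphere in standard symplectic $\mathbb R^4$ without closed characteristics. In particular, $S^3$ carries a nowhere vanishing $C^\infty$ vector field that preserves a smooth volume and has no periodic orbit.*

**The idea.** A perturbation supported in the base of a tower can be factored, and the factors placed on different floors, without changing the conjugacy class. Suppose that about $Q$ floors cross a larger box as vertical strips of width $1/Q$. Seen from that box, a Hamiltonian on one floor has its amplitude divided by $Q$ and its horizontal frequency multiplied by $Q$. This growth of frequency normally limits the regularity.

We split the Hamiltonian into about $Q$ Fourier sectors and turn each sector to the vertical. Each piece then has horizontal frequency about $Q$ times smaller, and goes on its own floor. The amplitude drops while the frequency barely grows. The rotations used to turn the sectors are large, but they do not depend on the Hamiltonian. We treat them as a new perturbation in the larger box and pass them on in the same way.

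Spreading a perturbation along a tower is classical. The use of shear-like factors that become small after rescaling is reminiscent of Turaev [T]. The deduction of Theorem B follows the plug scheme of [Sc, Ku2, GG].

## 2. Three lemmas

Let $S=[-1,1]^2$ and $S'=[-\frac1{10},\frac1{10}]^2$. Let $\mathcal G$ be the group of $C^\infty$ area-preserving diffeomorphisms of $\mathbb R^2$ supported in the interior of $S$. Products of maps are compositions. We write $\Lambda_*a=\Lambda a\Lambda^{-1}$, extended by the identity where needed.

Hamiltonians may depend piecewise smoothly on $t\in[0,1]$. We put $X_u=(\partial_yu,-\partial_xu)$ and write $\varphi_u$ for the time-one map. By the theorems of Smale and Moser, every element of $\mathcal G$ is $\varphi_u$ for some $u$ supported in the interior of $S$.

We write
$$u\prec(\delta;K_1,K_2)\quad\text{if}\quad|\partial_x^a\partial_y^bu|\le C_{a,b}\,\delta K_1^aK_2^b\ \text{ for all }a,b\ge0,$$
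uniformly in $t$. We abbreviate $(\delta;K,K)$ to $(\delta;K)$. The constants in a conclusion depend only on the constants in the hypotheses and on parameters declared fixed.

**Rescaling.** Let $\Lambda_j(x,y)=z_j+(x/Q,\lambda y)$, with $10^{-5}\le\lambda\le1$ and the sets $\Lambda_j(S)$ disjoint. Let $u_j\prec(\delta;K_1,K_2)$ be supported in $S$, with common constants. Then
$$\prod_j\Lambda_{j*}\varphi_{u_j}=\varphi_u,\qquad u=\frac\lambda Q\sum_ju_j\circ\Lambda_j^{-1}\prec(\delta/Q;\,QK_1,K_2).\tag{1}$$

**Small flows.** Let φ be the time-one map of a vector field $Y_t\prec(\epsilon;K)$, with $\epsilon K\le1$. Then
$$\varphi^{\pm1}-\mathrm{id}\prec(\epsilon;K),\qquad\varphi-\mathrm{id}-\int_0^1Y_t\,dt\prec(\epsilon^2K;K).\tag{2}$$
Moreover, precomposition with $\varphi^{\pm1}$ preserves every relation $\prec(\delta;K)$. These are the usual estimates for differential equations when $K=1$. The substitution $z\mapsto Kz$ gives the general case.

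Fix a radial function $V$, supported in $|z|\le3/4$ and equal to $-|z|^2/2$ on $|z|\le1/2$. Put $\rho_\vartheta=\varphi_{\vartheta V}$. On $|z|\le1/2$ this is the rotation by ϑ.

**Lemma 1 (time slicing).** *If $u\prec(\delta;K_1,K_2)$ is supported in $S'$ and $D\in\mathbb N$, then*
$$\varphi_u=\rho_{-\pi/2}\,\varphi_{u_D}\cdots\varphi_{u_1}\,\rho_{\pi/2},\qquad u_j\prec(\delta/D;K_2,K_1).$$

*Proof.* Take $u_j(t,z)=D^{-1}u\big((j-1+t)/D,\ \rho_{-\pi/2}z\big)$. ∎

**Lemma 2 (sector factorization).** *Fix $r\in\mathbb N$ and $0<\eta\le1/2$. Let $D$ be an integer, $2\le D\le Q\le K\le Q^{30}$, and $\delta\le Q^{-95}$. If $u\prec(\delta;K)$ is supported in $S'$, then*
$$\varphi_u=e\,h_r\cdots h_1,\qquad h_i=\prod_{j=1}^D\rho_{-j\pi/D}\,\varphi_{u_{ij}}\,\rho_{j\pi/D},$$
*where $e$ and the $u_{ij}$ are supported in $|z|\le1/2$, and*
$$u_{ij}\prec(\delta Q^\eta;K/D,K),\qquad e-\mathrm{id}\prec(\delta Q^{-r};K).$$

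*Proof.* Put $\tau=\tan(\pi/2D)\le2/D$. Let Π be the Fourier multiplier whose symbol is the indicator of $\{|\xi_1|\le\tau|\xi_2|\}$. It preserves real functions. We first show that, for $w$ supported in the unit disc,
$$w\prec(\delta';K)\ \Longrightarrow\ \Pi w\prec(\delta'Q^\eta;K/D,K).\tag{3}$$

We have $\partial_x^a\partial_y^b\Pi w=M_a\partial_y^{a+b}w$, where $M_a$ has symbol $s^a1_{[-\tau,\tau]}(s)$ with $s=\xi_1/\xi_2$. This function of $s$ has total variation at most $4\tau^a$. So it is a superposition, of total mass at most $4\tau^a$, of the symbols
$$1_{\{\xi_1/\xi_2>s'\}}=\tfrac12\big(1+\operatorname{sgn}(\xi_1-s'\xi_2)\operatorname{sgn}\xi_2\big).$$
By M. Riesz's theorem on the Hilbert transform, these multipliers are bounded on $L^p$ for $1<p<\infty$, uniformly in $s'$. Hence
$$\|\partial_x^a\partial_y^b\Pi w\|_p\le C\delta'\tau^aK^{a+b}.$$
Sobolev's inequality $\|F\|_\infty\le C_pK^{2/p}(\|F\|_p+K^{-1}\|\nabla F\|_p)$, with $p=60/\eta$, gives (3).

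Let $\delta_i=\delta Q^{-i}$, and let $\Delta_i$ be the closed centred disc of radius $(1+i/r)/4$. We construct the $h_i$ inductively. The hypothesis is that $e_i=\varphi_u(h_i\cdots h_1)^{-1}$ is supported in $\Delta_i$, and that some time-independent $w_i$ supported in $\Delta_i$ satisfies
$$w_i\prec(\delta_i;K),\qquad e_i-\mathrm{id}-X_{w_i}\prec(\delta_i^2K^3;K).\tag{4}$$
For $i=0$, take $w_0=\int_0^1u\,dt$ and use (2).

Given (4), choose a radial cutoff χ equal to $1$ on $\Delta_i$ and supported in $\Delta_{i+1}$. Put
$$u_{i+1,j}=\chi\cdot\Pi(w_i\circ\rho_{-j\pi/D}).$$
By (3) and $K/D\ge1$, this is $\prec(\delta_iQ^\eta;K/D,K)$. The $D$ rotated double sectors tile the frequency plane, so $\sum_ju_{i+1,j}\circ\rho_{j\pi/D}=w_i$.

Concatenating the $D$ flows and applying (2) gives
$$h_{i+1}-\mathrm{id}-X_{w_i}\prec(D^2\delta_i^2Q^{2\eta}K^3;K).$$
Since $D^2\delta_iQ^{2\eta}K^3\le Q^{-2}$, it follows that
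$$v:=e_{i+1}-\mathrm{id}=(e_i-h_{i+1})\circ h_{i+1}^{-1}\prec(\delta_{i+1};K).$$

Area preservation says that the form $v_1\,dy-v_2\,dx+v_1\,dv_2$ is closed. Let $w_{i+1}$ be its primitive vanishing outside $\Delta_{i+1}$. Then $w_{i+1}\prec(\delta_{i+1};K)$ and $X_{w_{i+1}}-v=v_1X_{v_2}\prec(\delta_{i+1}^2K;K)$. This proves (4) for $i+1$. Finally take $e=e_r$. ∎

In both lemmas, **the length of the word, and the positions and angles of its rotation letters, do not depend on $u$.** We call $\varphi_{u_j}$ and $\varphi_{u_{ij}}$ the *working letters*, and $e$ the *remainder*.

**Lemma 3 (towers).** *Let $F$ be an area-preserving surface diffeomorphism, and let ι be an embedding of $S$ with constant Jacobian. Suppose that the floors $F^i\iota(S)$, $0\le i\le T$, are disjoint. For $a_0,\dots,a_T\in\mathcal G$ put*
$$C=\prod_{i=1}^T(F^i\iota)_*(a_T\cdots a_i)^{-1}.$$
*Then*
$$F\prod_{i=0}^T(F^i\iota)_*a_i=C\circ\big(F\,\iota_*(a_T\cdots a_0)\big)\circ C^{-1}.$$

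*Proof.* Compose both sides on the right with $C$. For $i<T$, both resulting maps send floor $i$ to floor $i+1$ by $(a_T\cdots a_{i+1})^{-1}$ in the floor coordinates. Everywhere else both equal $F$. ∎

## 3. The smoothing theorem

A *scale* consists of a nondecreasing sequence of integers $m_n$ and a sequence of reals $Q_n>1$, for $n\ge0$, such that:

- $m_0=10^6$, and each integer $m\ge m_0$ occurs finitely often and at least $2m^2$ times;
- $Q_n^{1+1/m_n}\le Q_{n+1}\le Q_n^{1+2/m_n}$.

The scale is *Θ-slow* if $Q_n\ge\Theta(m_n)$ for all $n$. Such scales exist for every function Θ: take $Q_0$ large, and keep $m_n=m$ at least until $Q_n\ge\Theta(m+1)$. "Slow enough" means Θ-slow for a suitable Θ.

Summing a geometric series gives
$$Q_0\cdots Q_{n-1}\le Q_n^{m_n}.\tag{5}$$
The successive terms with $m_n=m$ are at least $\Theta(m)^{1+j/m}$, $j=0,1,\dots$. So slow enough scales also satisfy
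$$Q_n\ge10^5\cdot2^n,\qquad\sum_nQ_n^{-1/(2m_n)}<\infty.\tag{6}$$

**Theorem C.** *Given numbers $A(m,k)$, the following holds for every slow enough scale. Suppose that for each $n\ge0$ we are given:*

- *maps $\Lambda_{n,j}(x,y)=z_{n,j}+(x/Q_n,\lambda_ny)$, $1\le j\le J_n$, with disjoint images $\Lambda_{n,j}(S)\subset S'$, where $J_n\ge Q_n^{1-1/m_n}$ and $10^{-5}\le\lambda_n\le1$;*
- *a Hamiltonian $P_n$ supported in $S'$, with spatial norms $\|P_n\|_{C^k}\le A(m_n,k)Q_n^k$ for all $k$.*

*Then there are $g_n,a_{n,j}\in\mathcal G$ such that, for all $n\ge0$,*
$$g_{n+1}=a_{n,J_n}\cdots a_{n,1},\qquad g_n=\varphi_{P_n}\prod_{j=1}^{J_n}\Lambda_{n,j*}a_{n,j}.\tag{7}$$
*Moreover, for each $N_0$ the equations with $n\le N_0$ have a solution with $g_{N_0+1}=\mathrm{id}$. The maps $g_0$ of these solutions converge in $C^\infty$ to the $g_0$ above as $N_0\to\infty$.*

*Proof.* Put $D_n=\lceil Q_n^{1-2/m_n}\rceil$ and $\ell(N)=\max(0,N-m_N^2)$. If $\ell(N)\le n\le N$, then $m_n\in\{m_N-1,m_N\}$. For each $N$ we shall define maps $\gamma_{n,N}$, starting at level $n=N$ and stopping at level $\ell(N)$.

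**Step 1: the patterns.** For $\ell(N)\le n<N$, the map $\gamma_{n+1,N}$ will be written as a word $W_{n,N}$. If $N-n\le50$ we use Lemma 1 with $D=D_n$. Otherwise we use Lemma 2 with
$$D=D_n,\qquad Q=Q_N,\qquad r=2m_N^2,\qquad\eta=m_N^{-2}.$$
The patterns of all these words are known in advance.

For fixed $n$, concatenate these words in increasing order of $N$, and add a letter $E_{n+1}$ to be defined in Step 4:
$$W_{n,n+1}W_{n,n+2}\cdots E_{n+1}.\tag{8}$$
There are at most $(m_n+1)^2$ words, each of length at most $6(m_n+1)^2D_n+1$. So (8) has at most $10m_n^4D_n$ letters. For slow enough scales this is at most $J_n$, and also $2\le D_n\le Q_n$.

Number the letters from the right as $a_{n,1}=E_{n+1},a_{n,2},\dots$, and pad with identities. Let $\sigma_n$ be the product of the $\Lambda_{n,j*}a_{n,j}$ over the rotation letters. The maps $\sigma_n$ are thus determined before any other letter is chosen.

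**Step 2: descent from level $N$.** Write $m=m_N$ and $Q=Q_N$. In Steps 2 and 3, all constants depend only on $m$ and $A$.

Set $\gamma_{N,N}=\varphi_{P_N}\sigma_N$. By (1) and concatenation, it has a Hamiltonian $\prec(1;Q)$ supported in $S'$. Given $\gamma_{n+1,N}$, factor it as $W_{n,N}$. Let $\gamma_{n,N}$ be the product of the $\Lambda_{n,j*}a_{n,j}$ over the working letters of this word. By (1), it again has a Hamiltonian supported in $S'$.

In each of the first 50 steps, the size of this Hamiltonian changes by
$$(\delta;K_1,K_2)\mapsto\big(\delta/(D_nQ_n);\,Q_nK_2,K_1\big).$$
Here $Q^{0.999}\le D_n\le Q_n\le Q$. After these steps the size is therefore $(Q^{-99};Q^{26})$.

In each later step, Lemma 2 and (1) change the size by
$$(\delta;K)\mapsto\big(\delta Q^\eta/Q_n;\,KQ_n^{2/m_n}\big).\tag{9}$$
The factors $Q^\eta$ have product at most $Q$. By (5), the factors $Q_n^{2/m_n}$ have product at most $Q^3$. So $\delta\le Q^{-98}$ and $Q\le K\le Q^{29}$ throughout, and Lemma 2 always applies.

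**Step 3: what remains is small.** For $N\ge1$, the *residues* of $N$ are the following maps:

- $\gamma_{\ell(N),N}$, said to be born at level $\ell(N)$;
- $\Lambda_{n,j*}a_{n,j}$, where $a_{n,j}$ is the remainder of $W_{n,N}$, said to be born at level $n$.

There are at most $m^2+1$ of them. For a residue $a$ born at level $i$ and for $n\le i$, put
$$a^{[n]}=(\Lambda_{n,1}\cdots\Lambda_{i-1,1})_*a.$$
If $a-\mathrm{id}\prec(\delta;K)$, then $a^{[n]}-\mathrm{id}\prec(\delta;KQ_0\cdots Q_{i-1})$ with the same constants. Indeed, the rescaling has diagonal linear part with entries between $(Q_0\cdots Q_{i-1})^{-1}$ and $1$.

For a remainder, Lemma 2 and (5) therefore give
$$a^{[n]}-\mathrm{id}\prec(Q^{-2m^2};Q^{m+30}).$$

Now let $a=\gamma_{\ell(N),N}$. Assume $N\ge m^2$, which excludes only finitely many $N$. For $1\le i\le m$ we have $Q_{N-i}\ge Q^{1/8}$, because $(1+\frac2{m-1})^m<8$. By (9), $a$ has a Hamiltonian $\prec(Q^{-m/10};Q^{30})$. Also, since $(1+1/m)^{m^2}\ge2^m$,
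$$Q_0\cdots Q_{\ell(N)-1}\le Q_{\ell(N)}^m\le Q^{m2^{-m}}\le Q.$$
With (2), this gives
$$a^{[n]}-\mathrm{id}\prec(Q^{30-m/10};Q^{31}).$$

Take $k=\lfloor m/1000\rfloor$. In both cases $\|a^{[n]}-\mathrm{id}\|_{C^k}\le C(m,A)Q^{-2}$. The constant does not depend on the scale. Hence, for slow enough scales and every $n$,
$$\sum_a\|a^{[n]}-\mathrm{id}\|_{C^{\lfloor m_N/1000\rfloor}}\le Q_N^{-1},\tag{10}$$
where the sum runs over the residues of $N$ born at levels $\ge n$.

**Step 4: assembly.** Let $E_n$ be the product of the $a^{[n]}$ over all residues born at levels $\ge n$. Residues born at level $i$ occupy distinct rectangles $\Lambda_{i,j}(S)$ with $j\ge2$, so these factors have disjoint supports. By (10) and $m_N\to\infty$, the product converges in $C^\infty$. It is bijective and has Jacobian $1$, so $E_n\in\mathcal G$.

By construction, $E_n$ is the product of $\Lambda_{n,1*}E_{n+1}$ and the residues born at level $n$. Put
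$$g_n=\gamma_{n,n}\Big(\prod_{N>n,\ \ell(N)<n}\gamma_{n,N}\Big)E_n.$$
The word (8) equals $g_{n+1}$, which is the first equation in (7). The maps $\Lambda_{n,j*}a_{n,j}$ commute. Grouping them by type gives
$$\prod_j\Lambda_{n,j*}a_{n,j}=\sigma_n\Big(\prod_{N>n,\ \ell(N)<n}\gamma_{n,N}\Big)E_n,$$
which is the second equation.

For the last assertion, modify the construction for every $N>N_0$: replace $\gamma_{N,N}$ and all non-rotation letters of the words $W_{n,N}$ by the identity. The rotation letters of each such word cancel. So (7) still holds for $n\le N_0$, now with $g_{N_0+1}=\mathrm{id}$. Convergence of $g_0=\gamma_{0,0}E_0$ follows from (10). ∎

## 4. Proof of Theorem A

We work on $\mathbb T\times[-1-\varepsilon,1+\varepsilon]$ with $R(\theta,r)=(\theta+\alpha,r)$. All perturbations and conjugacies will be supported away from the boundary. Collapsing one boundary circle then gives the disc, with area preserved up to a constant factor.

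### 4.1. Towers

Let $q_k$ be the denominators of the convergents of α, and put $\beta_k=\|q_k\alpha\|$. We use these standard facts:

- $\frac12<q_{k+1}\beta_k<1$;
- $\|t\alpha\|\ge\beta_k$ for $0<t<q_{k+1}$;
- any $q_k$ consecutive points of an orbit meet every interval of length $3/q_k$.

The Roth condition gives $\log q_{k+1}/\log q_k\to1$.

We choose $w_n=\beta_{k_n}/4$ so that the numbers $Q_n=w_n/(10w_{n+1})$ belong to a slow enough scale. Fix $w_0$, and take $w_1$ so small that $Q_0\ge\max(1/w_0,\Theta(m_0))$. Inductively, (5) gives $1/w_{n+1}\le Q_n^{3m_n}$. So the admissible values of $\log(1/w_{n+2})$ contain an interval $[x,(1+\frac1{4m_n^2})x]$ with $x\ge\log Q_n$. If $\Theta(m_n)$ is large, this interval contains some $\log(4/\beta_k)$, by the Roth condition.

Put
$$T_n=q_{k_n+1},\qquad l_n=1+\varepsilon2^{-n-1},\qquad\iota_n(x,y)=(w_nx,l_ny),\qquad B_n=\iota_n(S).$$
Then $\frac18<T_nw_n<\frac14$. The intervals $i\alpha+(-2w_n,2w_n)$, $0\le i<T_n$, are disjoint. Hence so are the floors $R^iB_n$.

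Fix $n$, and let $0=t_0<t_1<\cdots$ be the times with $\|t\alpha\|\le w_n/200$. For slow enough scales,
$$T_n\le t_{j+1}-t_j\le w_n^{-1}Q_n^{1/(2m_n)}.$$
For the upper bound, the Roth condition gives gaps at most $C_\eta w_n^{-1-\eta}$, and we take $\eta=1/(12m_n^2)$. With $J=J_n=\lceil Q_n^{1-1/m_n}\rceil$, it follows that
$$t_{J+2}\le2Q_n^{-1/(2m_n)}T_{n+1}.\tag{11}$$

Call $n$ *long* if it is the first index with its value of $m_n$. If $n$ is long, let $j_*$ be the last index with $t_{j_*}\le T_{n+1}/100$. Otherwise let $j_*=J+2$. Write $t_*=t_{j_*}$.

For slow enough scales we always have $t_{J+2}\le t_*\le T_{n+1}/100$. For long $n$ we also have $t_*-t_{J+2}\ge T_{n+1}/200$.

### 4.2. Construction and proof of (1)

For $0\le j\le j_*$, the affine maps $\Gamma_{n,j}=\iota_n^{-1}R^{t_j}\iota_{n+1}$ send $S$ onto disjoint rectangles in
$$Z_n=\{|x|\le\tfrac1{100},\ |y|\le l_{n+1}/l_n\}.$$
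Let $L=\operatorname{diag}(10,1/10)$. The maps $\Lambda_{n,j}=L\Gamma_{n,j}$ have the form required in Theorem C.

Cutting off the Hamiltonian $(\log10)xy$ gives $s_n\in\mathcal G$ equal to $L$ on $Z_n$. Its Hamiltonian is $\prec(1;1,2^n)$, with constants depending only on ε. For each $m$, fix $b_m\in\mathcal G$ equal to the quarter-turn on $[-1+2^{-m},1-2^{-m}]^2$, as in [FS, Lemma 5.3]. Set
$$a_{n,0}=s_{n+1},\qquad a_{n,J+1}=b_{m_n}s_{n+1}^{-1},\qquad a_{n,j_*}=b_{m_n}^{-1},$$
and $a_{n,j}=\mathrm{id}$ for $J+1<j<j_*$.

Let $\varphi_{P_n}$ be the product of the $\Lambda_{n,j*}a_{n,j}$ over these indices. By (1) and (6), we can take $P_n\prec(1;Q_n)$ with constants depending only on $m_n$ and ε. Theorem C now provides $g_n$ and $a_{n,1},\dots,a_{n,J}$.

Put
$$\hat g_n=L^{-1}g_nL=\prod_{j=0}^{j_*}\Gamma_{n,j*}a_{n,j}.$$
This map is supported in $Z_n$, so $\hat g_n=s_n^{-1}g_ns_n$. Consequently $a_{n,j_*}\cdots a_{n,0}=\hat g_{n+1}$.

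Let $f_n=R\,\iota_{n*}\hat g_n$. Lemma 3 gives $f_n=C_nf_{n+1}C_n^{-1}$, where:

- $C_n$ is supported in the floors $R^iB_{n+1}$ with $1\le i\le t_*$, and preserves each of them;
- on the floors with $t_{J+1}<i\le t_*$, it equals $b_{m_n}$ in floor coordinates.

Set $f=f_0$ and $H_n=C_0\cdots C_{n-1}$, so that $f=H_nf_nH_n^{-1}$.

If $f$ has a point of period $p$, then so does each $f_n$. Since $f_n$ changes θ by α up to an error $2w_n$, we get $\|p\alpha\|\le2pw_n$ for all $n$. This is impossible.

The truncated solutions in Theorem C give smooth area-preserving conjugates of $R$ that converge to $f$. This proves (1).

### 4.3. Proof of (2)

For $j\ge1$ let
$$N_j=\bigcup_{0\le i\le T_j/100}\big(i\alpha+(-2w_j,2w_j)\big).$$
If the centre of a floor $R^iB_{n+1}$ avoids $N_1\cup\dots\cup N_n$, then $H_n$ is the identity on that floor.

*Claim. For any $t$, every run of at least $T_n/2$ consecutive integers contains an $i$ such that both $i\alpha$ and $(i+t)\alpha$ avoid $N_1\cup\dots\cup N_n$.*

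An orbit visits $N_j$ in blocks of length at most $T_j/100+1$, whose starting times are at least $T_j$ apart. In a run of length $\lceil T_j/2\rceil$, our two orbits therefore exclude at most two blocks. A run of length at least $T_j/10\ge T_{j-1}/2$ remains. Descending from $j=n$ to $j=1$ proves the claim.

Let $t\ge T_1/2$, and choose $n\ge1$ with $T_n/2\le t<T_{n+1}/2$. Apply the claim to the $\lceil T_n/2\rceil$ integers ending at $t_*$. We obtain $i$ with
$$t_{J+1}<i\le t_*<i+t<T_{n+1}$$
such that $H_n$ is the identity on floors $i$ and $i+t$.

On floor $i$ we have $f_{n+1}^t=R^t$. Therefore $f^t$ maps floor $i$ to floor $i+t$ by $b_{m_n}^{-1}$ in floor coordinates. This changes the $r$-coordinate of some point by at least $1$. The finitely many remaining iterates also differ from the identity, which gives the inequality in (2).

A topological conjugate of a rotation is $C^0$-rigid, so $f$ is not one.

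### 4.4. Proof of (3)

The compact invariant sets $H_n(\{|r|\le l_n\})$ decrease. Their intersection $X$ has area $2$, out of a total of $2+2\varepsilon$.

Write $z_n=H_n^{-1}z=(\theta_n,r_n)$, so that $z_n=C_nz_{n+1}$. Since $|\theta_n-\theta_{n+1}|\le2w_{n+1}$, the limit $\pi(z)=\lim\theta_n$ exists and is continuous. It satisfies
$$|\pi(z)-\theta_n|\le4w_{n+1},\qquad\pi\circ f=\pi+\alpha.$$
By unique ergodicity of the rotation, π sends normalized area on $X$ to Lebesgue measure. It suffices to show that π is injective on a Borel subset of $X$ of full measure.

Let $U_n$ be the union of the following sets:

- the floors $R^iB_{n+1}$ with $1\le i\le t_{J+2}$;
- for long $n$, the parts of the floors with $t_{J+2}<i\le t_*$ that lie outside the square $[-1+2^{-m_n},1-2^{-m_n}]^2$ in floor coordinates;
- the points whose θ-coordinate is within $8w_{n+2}$ of some $i\alpha\pm w_{n+1}$ with $0\le i<T_{n+1}$.

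Their areas are $O(Q_n^{-1/(2m_n)})$, $O(2^{-m_n})$ and $O(Q_{n+1}^{-1})$, respectively. There is one long index for each $m$, so $\sum\operatorname{area}(U_n)<\infty$ by (6). Hence almost every $z$ satisfies $z_{n+1}\notin U_n$ for all large $n$.

For long $n$, let $V_n\subset\mathbb T$ be the projection of the floors with $t_{J+2}<i\le t_*$. Then
$$|V_n|\ge1/800,\qquad|V_n\triangle(V_n+\alpha)|\le4w_{n+1}.$$
So $\limsup V_n$ has positive measure and is invariant modulo null sets. It therefore has full measure, and almost every $z\in X$ satisfies $\pi(z)\in V_n$ infinitely often.

Let $z,z'\in X$ have both properties, and suppose $\pi(z)=\pi(z')$. Then $|\theta_{n+1}-\theta'_{n+1}|\le8w_{n+2}$. For all $n$ beyond some $n_0$, one of two things happens. Either $C_n$ fixes both $z_{n+1}$ and $z'_{n+1}$, or both lie in one floor and $C_n$ acts on them by the quarter-turn. The second case occurs infinitely often.

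Put $\|(\theta,r)\|_j=\max(|\theta|/w_j,|r|/l_j)$ and $d_n=\|z_n-z'_n\|_n$. In both cases,
$$d_n\le\|z_n-z'_n\|_{n+1}=d_{n+1}.$$
In the second case the two floor coordinates are exchanged, so
$$d_n\le\max(8w_{n+1}/w_n,\ 8w_{n+2}/w_{n+1}).$$
The right side tends to $0$. Hence $d_{n_0}=0$ and $z=z'$. This proves Theorem A. ∎

## 5. An aperiodic map of the cylinder

Let $\mathcal C=(\mathbb R/8\mathbb Z)\times\mathbb R$, with coordinates $(x,y)$. We regard $S$ as a subset of $\mathcal C$.

**Proposition 4.** *There are a smooth symplectomorphism $F_0$ of $\mathcal C$ and a map $g_0\in\mathcal G$ with the following properties.*

1. *$F_0$ strictly increases $y$ everywhere, and increases it by at least $1$ outside a compact set.*
2. *$f=F_0g_0$ has no periodic point, but has arbitrarily long orbit segments in $\{|y|\le1\}$.*

*Proof.* Fix $c=1/100$, $\lambda=10^{-5}$ and a slow enough scale. Let $v:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$, and positive exactly on $(-2,2)$. Put
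$$\kappa(x,y)=(x,y+cv(x)),\qquad I^-=[-3c,-c],\qquad I^+=[c,3c].$$
For an interval $I$, write $\hat I=I\times[-2\lambda,2\lambda]$.

Define charts by $\iota_0=\mathrm{id}$ and $\iota_{n+1}(x,y)=\iota_n(-2c+x/Q_n,\lambda y)$. Put $\Sigma_n=\iota_n((-2,2)\times\mathbb R)$ and $\kappa_n=\iota_{n*}\kappa$. We construct symplectomorphisms $G_n$ such that:

- **(a)** $G_n$ never decreases $y$.
- **(b)** On each rectangle $\iota_n(\hat I^\pm)$, the first return time to $\Sigma_n$ is constant. In the chart $\iota_n$, the return map is the translation onto $\hat I^\mp$.
- **(c)** $F_n=G_n\kappa_n$ has no periodic point.

We give the inductive step first and construct $G_0$ afterwards.

**The itinerary.** Work in the chart $\iota_n$, with $Q=Q_n$ and $J=J_n=\lfloor cQ/10\rfloor$. Put $x_0=-2c$, and $x_j=2c+3j/Q$ for $1\le j\le J+1$. Let
$$X_j=x_j+[-1,1]/Q,\qquad X_j^\pm=x_j+I^\pm/Q,\qquad Y=x_{J+1}+[-c,c]/Q.$$
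Then $X_0\subset I^-$, while $X_1,\dots,X_J,Y\subset I^+$. We want the successive returns of the corresponding rectangles under $G_{n+1}$ to be the translations
$$X_0\to X_1\to\cdots\to X_J,\qquad X_J^-\to Y\to X_0^+,\qquad X_J^+\to X_0^-.\tag{12}$$
By (b), it suffices to precede $G_n$ by a map that translates the rectangles over the *source intervals*
$$X_0,\dots,X_{J-1},\quad X_J^-,\quad X_J^+,\quad Y$$
to those over
$$X_1-4c,\dots,X_J-4c,\quad Y-4c,\quad X_0^-+4c,\quad X_0^++4c.$$

Both lists are ordered from left to right. Move each source interval to its target at constant velocity during $t\in[0,1]$. The gaps stay at least $2c/Q$ wide. The velocities are at most $6c$ in absolute value, and $X_1,\dots,X_{J-1}$ share one velocity.

**A flow that never descends.** Choose functions $Z_t(x)$ and $\zeta_t(x)$, smooth in $(t,x)$ and with $k$-th $x$-derivatives $O_k(Q^k)$, as follows.

- $Z_t$ is supported in $(-4c,4c)$. Near each moving interval it equals the velocity of that interval, and it is monotone on each complementary interval. Thus $|Z_t'|$ is smooth and $\int|Z_t'|\le60c<1$.
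- $\zeta_t$ takes values in $[0,1]$ and vanishes exactly on the moving intervals. It is at most $1/2$ on $[-4c,4c]$, and equals $1$ for $|x|\ge5c$.

Let $\nu(x)=cv(x)-c\lambda v(Q(x+2c))$. This function is positive exactly on $(-2,2)$, and $\nu\ge c/2$ on $[-1,1]$. Choose $W(x)$ with $W'=-\nu$. If $\kappa'$ denotes $\kappa_{n+1}$ in our chart, then $\varphi_W=\kappa\kappa'^{-1}$.

Fix a bump function $\psi\ge0$ of integral $1$ supported in $(5c,6c)$. Define a function $A_t(x)$, supported in $[-6c,6c]$, by
$$A_t'=(1-\zeta_t)\nu-3\lambda|Z_t'|-\mu_t\psi,$$
where
$$\mu_t=\int\big((1-\zeta_t)\nu-3\lambda|Z_t'|\big)\,dx\ge2c^2-3\lambda>0.$$
Let $\chi(y)\in[0,1]$ be supported in $[-3\lambda,3\lambda]$ and equal to $1$ exactly on $[-2\lambda,2\lambda]$. Put
$$U_t(x,y)=W(x)+\chi(y)\big(A_t(x)+yZ_t(x)\big).\tag{13}$$

On the moving rectangles, $X_U=(Z_t,0)$. Everywhere, the vertical velocity satisfies
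$$-\partial_xU_t\ge(1-\chi+\chi\zeta_t)\,\nu.$$
So $\varphi_U$ performs the required translations. It strictly raises every other point with $|x|<2$, and it is the identity for $|x|\ge2$.

**The induction.** Set $G_{n+1}=G_n\,\iota_{n*}\varphi_U$. Property (a) is clear. Property (b) follows from (12), because the intermediate returns lie over $I^+$ and so miss $\Sigma_{n+1}$.

For (c), consider a periodic orbit of $F_{n+1}$. It must meet $\Sigma_n$, since $F_{n+1}=F_n$ elsewhere. None of the factors of $F_{n+1}$ can raise $y$ along it. So at every visit to $\Sigma_n$ it is fixed by $\kappa'$, and it lies in a source rectangle. By (12) it eventually reaches $\hat X_0$, where $\kappa'$ raises it. This is a contradiction.

**The initial map.** On $\mathbb R/8\mathbb Z$, move $I^-$ to $I^+$ with velocity $4c$, and move $I^+$ to $I^-$ with velocity $8-4c$. Use (13) on the cylinder, with $\nu\equiv1$, $\zeta_t\le1/2$, and ψ a moving bump in one of the two gaps. Now $\int|Z_t'|\le16$, so $\mu_t\ge4-48\lambda>0$.

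The function $W=-x$ is multivalued, but $X_U$ is well defined. The map $G_0=\varphi_U$ satisfies (a) and (b), and it strictly raises all points outside $\hat I^\pm$. Hence $F_0=G_0\kappa_0$ satisfies assertion (1), and therefore (c).

**Smoothing.** We have $F_{n+1}=F_n\,\iota_{n*}p_n$, where
$$p_n=\kappa^{-1}\varphi_U\kappa'=\kappa'^{-1}(\varphi_W^{-1}\varphi_U)\kappa'.$$
Thus $p_n$ is generated by $P_n=(U_t-W)\circ\varphi_{tW}\circ\kappa'$. This Hamiltonian is supported in $\{|x|\le6c,\ |y|\le3\lambda+2c\}\subset S'$. The two inner maps are explicit vertical shears, so $P_n\prec(1;Q_n)$ with absolute constants.

On $X_0\times[-\lambda,\lambda]$, the map $\kappa'$ is the translation by $(0,c\lambda)$. By (12), there are times $0<t_1<\dots<t_J$ such that, on $S$,
$$F_{n+1}^{t_j}\iota_{n+1}=\iota_n\Lambda_{n,j},\qquad\Lambda_{n,j}(x,y)=(x_j+x/Q_n,\ c\lambda+\lambda y).$$
The iterates of $\iota_{n+1}(S)$ at times $1,\dots,t_J$ miss $\Sigma_{n+1}$. Together with $\iota_{n+1}(S)$ they therefore form a tower, which lies in $\{|y|<1\}$.

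Apply Theorem C, and put $f_n=F_n\,\iota_{n*}g_n$. By (7) and Lemma 3, applied to $F_{n+1}$, the map $f_n$ is conjugate to $f_{n+1}$. The conjugacy is supported in $\{|y|<1\}$.

By (c), a periodic orbit of $f_{n+1}$ must meet $\iota_{n+1}(S)$. It then climbs the tower, so its period exceeds $J_n$. Since $J_n\to\infty$, the map $f=f_0$ has no periodic orbit. The same towers give arbitrarily long orbit segments of $f$ in $\{|y|\le1\}$. ∎

## 6. Proof of Theorem B

**Suspension.** By Proposition 4(1), $F_0$ generates a free, proper, cocompact action on $\mathcal C$. The quotient $\hat\Sigma$ is a torus with an area form σ. Its area is at least $8$, since an annulus $\{y_0<y<y_0+1\}$ with $y_0$ large embeds in it. The image of $S$ has area at most $4$, so it misses some closed disc $\Delta\subset\hat\Sigma$.

Choose a smooth function $h$ on $\mathcal C$ with $h\circ F_0=h+1$ that is constant on each lift of Δ. Give $\mathcal C\times\mathbb R^2$ the form $dx\wedge dy+dt\wedge dE$. Let $\mathcal N$ be its quotient by $(z,t,E)\mapsto(F_0z,t-1,E)$.

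The time-one map of the Hamiltonian $E\,h(z)$ is
$$(z,t,E)\mapsto\big(\varphi_{Eh}(z),\ t+h(z),\ E\big).\tag{14}$$
The flow of $h$ commutes with $F_0$, and it is complete because it descends to $\hat\Sigma$. So (14) induces a symplectomorphism
$$\mathcal N\cong(\hat\Sigma\times\mathbb R^2,\ \sigma+ds\wedge dE).$$
It preserves $E$ and the part lying over Δ.

Generate $g_0$ by a smooth Hamiltonian $K(t,z)$ compactly supported in $(0,1)\times S$, and regard $K$ as a function on $\mathcal N$. The characteristic flow of the hypersurface $M=\{E=-K\}$ is the suspension of $f=F_0g_0$. Hence $M$ has no closed characteristic.

Let $\Sigma=\hat\Sigma\setminus\operatorname{int}\Delta$. For large $T$, the hypersurface $M$ is obtained from $\{E=0\}$ by an isotopy supported in the interior of $\Sigma\times[-T,T]^2$. On the unchanged part, characteristics run parallel to the $s$-axis in the positive direction.

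Some characteristic entering at $s=-T$ never reaches $s=T$. Suppose otherwise. By compactness, the transit times are bounded. The union of the entering characteristics is then open and closed in the connected manifold $M$, so it is all of $M$. The time spent by a characteristic in any given compact set is therefore uniformly bounded. This contradicts Proposition 4(2).

Let $z_*\in\operatorname{int}\Sigma$ be the entry point of such a *trapped* characteristic.

**The plug.** Translate the modified piece into $-2T\le s\le0$. Join it to its image under the symplectic involution $(z,s,E)\mapsto(z,-s,-E)$. This gives a hypersurface in
$$\Omega=\Sigma\times[-2T,2T]\times[-T,T],$$
isotopic to $\{E=0\}$ relative to a neighbourhood of $\partial\Omega$. It has three properties:

- It contains no closed characteristic, since neither half does and $s=0$ is crossed in only one direction.
- A characteristic that enters at $(z,-2T,0)$ and later leaves does so at $(z,2T,0)$, by symmetry.
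- The characteristic entering over $z_*$ never leaves.

**Insertion.** An irrational ellipsoid in $\mathbb R^4$ has exactly two closed characteristics. Near a point of one of them, choose Darboux coordinates $(z,s,E)$ in which the ellipsoid is $\{E=0\}$.

Following Schweitzer [Sc], immerse a torus with one hole in the $z$-plane as a small disc with two crossing bands. Call the immersion $j$, and arrange that the interior of its image contains the projection of the closed characteristic. Give the surface the area form $j^*(dx\wedge dy)$. Choose a small function $k$ on it such that $(j,k)$ is an embedding. As in (14), the map
$$(z,s,E)\mapsto\big(j(\varphi_{Ek}z),\ s+k(z),\ E\big)$$
is symplectic. For a slightly smaller surface $\Sigma'$ and small $a>0$, it embeds $\Sigma'\times[-a,a]^2$, with the ellipsoid corresponding to $E=0$.

For small $\mu>0$, Moser's theorem embeds $(\Sigma,\mu\sigma)$ symplectically in the interior of $\Sigma'$. Area-preserving diffeomorphisms act transitively on interior points, so we may send $z_*$ to a point on the closed characteristic. Scaling $(s,E)$ by $\sqrt\mu$ then embeds Ω, with its symplectic form multiplied by μ. This does not change characteristics.

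Replace the flat part of the ellipsoid in this copy of Ω by the plug. Do the same at the other closed characteristic, in a disjoint ball. The result is a $C^\infty$ embedded three-sphere.

A closed characteristic of this sphere cannot lie inside a plug. Replacing each of its passages through a plug by the straight segment gives a closed characteristic of the ellipsoid that avoids both trapped entry points. No such characteristic exists.

Finally, the sphere is a regular level of a smooth Hamiltonian. Its Hamiltonian vector field is nowhere zero there and preserves a smooth volume on the level. This proves Theorem B. ∎

## References

- [AK] D. Anosov, A. Katok, *New examples in smooth ergodic theory. Ergodic diffeomorphisms*, Trans. Moscow Math. Soc. 23 (1970).
- [AFLXZ] A. Avila, B. Fayad, P. Le Calvez, D. Xu, Z. Zhang, *On mixing diffeomorphisms of the disc*, Invent. Math. 220 (2020).
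- [B] B. Bramham, *Pseudo-rotations with sufficiently Liouvillean rotation number are $C^0$-rigid*, Invent. Math. 199 (2015).
- [FK1] B. Fayad, R. Krikorian, *Herman's last geometric theorem*, Ann. Sci. Éc. Norm. Supér. 42 (2009).
- [FK2] B. Fayad, R. Krikorian, *Some questions around quasi-periodic dynamics*, Proc. ICM 2018, arXiv:1809.10375.
- [FS] B. Fayad, M. Saprykina, *Weak mixing disc and annulus diffeomorphisms with arbitrary Liouville rotation number on the boundary*, Ann. Sci. Éc. Norm. Supér. 38 (2005).
- [FSW] B. Fayad, M. Saprykina, A. Windsor, *Non-standard smooth realizations of Liouville rotations*, Ergodic Theory Dynam. Systems 27 (2007).
- [Gi] V. Ginzburg, *The Hamiltonian Seifert conjecture: examples and open problems*, arXiv:math/0004020.
- [GG] V. Ginzburg, B. Gürel, *A $C^2$-smooth counterexample to the Hamiltonian Seifert conjecture in $\mathbb R^4$*, Ann. of Math. 158 (2003).
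- [H] M. Herman, *Some open problems in dynamical systems*, Proc. ICM 1998, Vol. II, 797–808.
- [Ku1] K. Kuperberg, *A smooth counterexample to the Seifert conjecture*, Ann. of Math. 140 (1994).
- [Ku2] G. Kuperberg, *A volume-preserving counterexample to the Seifert conjecture*, Comment. Math. Helv. 71 (1996).
- [LWY] Z. Liu, J. Wang, P. Yu, *Non-rigid disk pseudo-rotations in $C^1$ and $C^{1,\beta}$*, arXiv:2610.09986.
- [Sc] P. Schweitzer, *Counterexamples to the Seifert conjecture and opening closed leaves of foliations*, Ann. of Math. 100 (1974).
- [T] D. Turaev, *Polynomial approximations of symplectic dynamics and richness of chaos in non-hyperbolic area-preserving maps*, Nonlinearity 16 (2003).
- [WY] J. Wang, P. Yu, *Rigidity and non-rigidity of disk pseudo-rotations below $C^2$*, arXiv:2611.25362.
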